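# Inverse Littlewood–Offord theorems down to exponentially small concentration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nguyen and Vu proved that if a random signed sum of $v_1,\dots,v_n$ has an atom of mass $\rho\ge n^{-O(1)}$, then all but $m\ge n^{\varepsilon}$ of the $v_i$ lie in a proper generalized arithmetic progression of bounded rank $r$ and size $O(\rho^{-1}m^{-r/2})$. We prove this size bound for all $\rho\ge\exp(-m^c)$, with implied constant $(2r)^{O(r)}$, which is optimal up to the constant in the exponent. For ellipsoidal progressions we prove a sharp inverse theorem in the full range $\rho\ge e^{-cm}$, in every abelian group. The proof replaces Freiman-type theorems by reverse Minkowski inequalities.

## 1. Introduction

Let $v_1,\dots,v_n$ be elements of an abelian group $G$, and let $\xi_i$ be independent and uniform on $\{0,1\}$. Put
$$\rho=\max_{g\in G}\mathbb P\Big(\sum_i\xi_iv_i=g\Big),\qquad L=\log(e/\rho).$$
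If $G$ is torsion-free, random signs give the same value of $\rho$. The letter $m$ denotes the permitted number of exceptional terms, counted with multiplicity. Constants are absolute unless indicated otherwise.

A *symmetric GAP of rank $r$* is a set $\{\sum_{i\le r}t_ig_i:t_i\in\mathbb Z,\ |t_i|\le N_i\}$. It is *proper* if these sums are distinct.

### Previous results

Tao and Vu [TV1, TV2] introduced the problem of describing the $v_i$ when $\rho$ is large. Sharpening their results, Nguyen and Vu [NV, Theorems 2.1 and 2.5] proved the following. If $G$ is torsion-free, $\rho\ge n^{-A}$ and $n^\varepsilon\le m\le n$, then all but $m$ terms lie in a proper symmetric GAP $P$ of rank $r=O_{A,\varepsilon}(1)$ with
$$|P|=O_{A,\varepsilon}(\rho^{-1}m^{-r/2}).\tag{1}$$
The constant in their main tool is triply exponential. Tao [T] recovered (1) from a non-abelian theorem, also in the polynomial range.

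Beyond that range, the strongest progression theorem I know is due to Götze and Zaitsev [GZ, Theorem 3], building on inequalities of Arak. Let the $v_i$ be real, and suppose $m\ge C(k+1)^5\rho^{-2/(k+1)}$ for an integer $k\ge0$. Then all but $2m$ terms lie in a convex progression, not necessarily proper, of rank at most $k$ and size
$$O(1+C^{k}\rho^{-1}m^{-1/2}).$$
They also lie in a proper GAP that is larger by a factor $(Ck)^{15k^2/2}$. This theorem needs $m\gtrsim L^5$, and it saves $m^{-1/2}$ rather than $m^{-r/2}$. Its bound for proper GAPs is superpolynomial in $1/\rho$ once $L/\log^2m\to\infty$.

For every $\rho$, a maximal dissociated subset shows that all $v_i$ lie in the $\{-1,0,1\}$-span of at most $\log_2(1/\rho)$ elements [TV1]. The Diophantine bounds of [RV] and the counting theorem of [FJLS] also apply to very small $\rho$, but they do not produce a progression as in (1).

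### New results

Throughout, put
$$R=\frac{L}{\log(m/L)}.$$

**Theorem 1.** *There is an absolute constant $C$ such that the following hold when $G$ is torsion-free.*

*(a) If $m\ge(2L)^C$, then all but at most $m$ terms lie in a proper symmetric GAP $P$ of rank $r\le CL/\log m$ with*
$$|P|\le(2r)^{Cr}\rho^{-1}m^{-r/2}.$$

*(b) If $m\ge CL$, the same holds with $r\le CR$ and $|P|\le(R+2)^{CR}\rho^{-1}m^{-r/2}$.*

Here $0^0=1$. Part (a) contains (1), with a constant that depends only on the rank. For $m=\varepsilon n$ it applies down to $\rho=\exp(-n^c)$. For polynomially small $\rho$ it allows polylogarithmically many exceptions.

Sharper bounds hold when boxes are replaced by ellipsoids. A *Euclidean group* is a finitely generated abelian group $A$ with a Euclidean norm on $A_{\mathbb R}=A\otimes\mathbb R$. Its torsion elements have norm zero, and we set
$$\det A=\operatorname{covol}(A/A_{\rm tors})/|A_{\rm tors}|.$$
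An *ellipsoidal progression* is a set
$$Q=\phi(\{a\in A:|a|\le1\}),$$
where $A$ is a Euclidean group generated by its elements of norm at most $1$, and $\phi:A\to G$ is a homomorphism. It is *proper* if $\phi$ is injective on those elements. Its rank is $r=\operatorname{rk}A$. Its volume is $\operatorname{vol}Q=\omega_r/\det A$, where $\omega_r$ is the volume of the unit ball in $\mathbb R^r$ and $\omega_0=1$. For $A=\mathbb Z^r$ this is the ordinary volume of the defining ellipsoid.

**Theorem 2.** *There is an absolute constant $C$ such that the following hold in every abelian group.*

*(a) If $m\ge CL$, then all but at most $m$ terms lie in a proper ellipsoidal progression $Q$ of rank $r\le20R$ with*
$$\operatorname{vol}Q\le C^{R+1}\rho^{-1}m^{-r/2},\qquad |Q|\le C^{R+1}\rho^{-1}(r/m)^{r/2}.$$

*(b) If $m\ge CL\log^4(2L)$, there is such a $Q$, again of rank $r\le20R$, satisfying instead*
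$$\operatorname{vol}Q\le C\rho^{-1}\Big(\frac{C\log^4(r+e)}{m}\Big)^{r/2}.$$
*Moreover, if $r\ge1$, every nonzero element of $\ker\phi$ has norm at least $\sqrt{m/r}\,/(C\log^2(r+e))$.*

For $m=\varepsilon n$ and large $n$, part (a) covers all $\rho\ge e^{-c\varepsilon n}$; note that always $\rho\ge2^{-n}$. The factor $C^R$ is $e^{o(L)}$ whenever $m/L\to\infty$.

Lemma 5 below is a converse to the volume bound. Section 7 shows that the rank bound $O(R)$, the factor $r^{r/2}$ in Theorem 2(a), and a factor $r^{\Omega(r)}$ in Theorem 1(a) are all necessary. We treat atoms only, and not the small-ball versions in [NV].

## 2. Euclidean groups and Gaussian mass

A *lattice* is a torsion-free Euclidean group. A subgroup $B\le A$ carries the restricted norm, and $A/B$ carries the quotient norm, which is the distance to $B_{\mathbb R}$. We write $A^*=\operatorname{Hom}(A,\mathbb Z)$ for the dual lattice, and $tA$ for $A$ with its norm multiplied by $t$. We have
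$$\det A=\det B\,\det(A/B),\qquad \det(B\cap B')\det(B+B')\le\det B\,\det B'.\tag{2}$$
The inequality holds because the isomorphism $B/(B\cap B')\to(B+B')/B'$ does not increase norms. A Euclidean group has only finitely many subgroups with determinant below a given bound.

Put $\theta(A)=\sum_{a\in A}e^{-\pi|a|^2}$. Poisson summation gives
$$\theta(A)=\frac{\theta(A^*)}{\det A},\qquad \theta(A)\le\theta(B)\theta(A/B),\qquad \theta(t^{-1}A)\le t^{\operatorname{rk}A}\theta(A)\quad(t\ge1).\tag{3}$$
The middle inequality uses the fact that shifting a lattice cannot increase its Gaussian mass.

Call a lattice $\Gamma$ *$t$-sparse* if $\det\Gamma'\ge t^{\operatorname{rk}\Gamma'}$ for all $\Gamma'\le\Gamma$. Call it *stable* if it is $1$-sparse and has determinant $1$. We use three standard facts.

- $\Gamma^*$ is $t^{-1}$-sparse if and only if each torsion-free quotient of $\Gamma$ of rank $j$ has determinant at most $t^j$.
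- If $\Gamma'\le\Gamma$ is primitive and both $\Gamma'$ and $\Gamma/\Gamma'$ are $t$-sparse, then so is $\Gamma$. This follows from (2). Dually, if $\Gamma'^*$ and $(\Gamma/\Gamma')^*$ are $t$-sparse, then so is $\Gamma^*$.
- Every lattice has a *canonical filtration* $0=\Gamma_0<\dots<\Gamma_p=\Gamma$ with $\Gamma_l/\Gamma_{l-1}=\alpha_lS_l$, where each $S_l$ is stable and $\alpha_1<\dots<\alpha_p$ (see [RS, §2]).

Write $T(k)=10(\log k+2)$.

**Lemma 3 (reverse Minkowski inequalities).** *There is an absolute constant $C_1\ge1$ such that every $t$-sparse lattice $\Gamma$ of rank $k\ge1$ satisfies:*

*(a) $\theta(\Gamma)\le e^{C_1k/t}$ if $t\ge1$;*

*(b) $\theta(\Gamma)\le3/2$ if $t\ge T(k)$.*

Part (b) is the theorem of Regev and Stephens-Davidowitz [RS, Theorem 1.2]. Part (a) follows by their method and is proved in the appendix. I claim no novelty for it; see [LRR] for recent work on such inequalities.

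Let $\psi_*(x)=x\log(80\log(x+e))$. Direct calculation shows that $\psi_*$ is increasing and strictly convex on $[0,\infty)$, and that for integers $r\ge1$,
$$e^{\psi_*(r)}\ge(4T(r))^r,\qquad e^{\psi_*(r)-\psi_*(r-1)}\le80e\log(r+e).\tag{4}$$

**Lemma 4.** *Every Euclidean group $N$ satisfies*
$$\text{(a)}\ \ \theta(N)\le e^{C_1\operatorname{rk}N}\max_{B\le N}\frac1{\det B},\qquad \text{(b)}\ \ \theta(N)\le e^2\max_{B\le N}\frac{e^{\psi_*(\operatorname{rk}(N/B))}}{\det B}.$$

*Proof.* Take the canonical filtration of $\Gamma=N^*$. Let $r_i=\operatorname{rk}\Gamma_i$, and let $B_i\le N$ be the annihilator of $\Gamma_i$. Then $\operatorname{rk}(N/B_i)=r_i$ and $\det B_i=\det N\det\Gamma_i$. By (3), for any $t\ge\alpha_i$,
$$\theta(N)\det B_i=\theta(\Gamma)\det\Gamma_i\le t^{r_i}\prod_{l\le i}\theta(tS_l)\prod_{l>i}\theta(\alpha_lS_l).$$
For $i=0$ only the last product is present.

For (a), let $i$ be the last index with $\alpha_i<1$, or $0$ if there is none. Take $t=1$ and apply Lemma 3(a) to every factor.

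For (b), let $i$ be the last index with $\alpha_i<2T(r_i)$, or $0$ if there is none. If $i>0$, take $t=2T(r_i)$. By Lemma 3(b), $t^{r_i}\prod_{l\le i}\theta(tS_l)\le(4T(r_i))^{r_i}$. Nonzero vectors of $S_l$ have norm at least $1$, so for $l>i$,
$$\theta(\alpha_lS_l)-1\le e^{-3\pi T(r_l)^2}\big(\theta(T(r_l)S_l)-1\big)\le r_l^{-2}.$$
The $r_l$ are distinct, so the last product is at most $e^2$. ∎

**Lemma 5.** *An ellipsoidal progression $Q$ of rank $r$ has $|Q|\le(3r)^{r/2}\operatorname{vol}Q$. If $v_1,\dots,v_n\in Q$ and $r\le n$, then*
$$\operatorname{vol}Q\ge\tfrac34\big(\tfrac23\big)^r\rho^{-1}n^{-r/2}.$$

*Proof.* The lattice $A/A_{\rm tors}$ has $r$ independent vectors of norm at most $1$, so its Voronoi cell lies in the ball of radius $\sqrt r/2$. Comparing volumes, any ball of radius $t$ contains at most $(t+\sqrt r/2)^r\operatorname{vol}Q$ elements of $A$. Taking $t=1$ proves the first claim.

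For the second, lift each $v_i$ to some $a_i$ with $|a_i|\le1$. By Chebyshev's inequality, $\sum\xi_ia_i$ lies within $\sqrt n$ of its mean with probability at least $3/4$. Take $t=\sqrt n$ and apply the pigeonhole principle. ∎

## 3. Removing the exceptional terms

We may assume that the $v_i$ generate $G$. The next lemma is a weighted form of the Halász-type double counting in [NV]. It is the only place where terms are discarded.

**Lemma 6.** *There is a finite set $X\subset G$, containing all but at most $m$ terms, with the following property. Let $x_1,\dots,x_k\in X$, with repetitions allowed, and let $u_j>0$ satisfy $\sum u_j\le m$. Give $E=\mathbb Z^k$ the norm $|z|^2=\sum z_j^2/u_j$, and let $\Lambda=\{z\in E:\sum z_jx_j=0\}$. Then*
$$\rho\le\det E\cdot\theta(\Lambda).\tag{5}$$

*Proof.* For $\chi\in\widehat G=\operatorname{Hom}(G,\mathbb R/\mathbb Z)$, put $f_i(\chi)=\pi\|\chi(v_i)\|^2$, where $\|\cdot\|$ is the distance to $\mathbb Z$. For $w\in[0,\infty)^n$, put
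$$Z(w)=\int_{\widehat G}e^{-\sum w_if_i}\,d\chi,$$
with respect to Haar probability measure. Fourier inversion and the bound $|\cos\pi t|\le e^{-\pi\|t\|^2}$ give $\rho\le Z(\mathbf 1)$.

Let $\nu$ be the probability measure with density $e^{-\sum f_i}/Z(\mathbf 1)$. Put $c_i=\int f_i\,d\nu$, $c=\sum c_i$, and $I=\{i:c_i\le c/m\}$. At most $m$ indices lie outside $I$. Let $X=\{v_i:i\in I\}$. If $w$ is supported on $I$ and $\sum w_i\le m$, then Jensen's inequality gives
$$\frac{Z(w)}{Z(\mathbf 1)}=\int e^{\sum(1-w_i)f_i}\,d\nu\ge e^{c-\sum w_ic_i}\ge1.$$
Hence $\rho\le\int\prod_je^{-\pi u_j\|\chi(x_j)\|^2}d\chi$. Now insert
$$e^{-\pi u\|t\|^2}\le\sum_{l\in\mathbb Z}e^{-\pi u(t+l)^2}=u^{-1/2}\sum_{z\in\mathbb Z}e^{-\pi z^2/u}e^{2\pi izt}$$
and integrate over $\chi$. ∎

## 4. A model of low rank

Fix $X$ as in Lemma 6, and put
$$s=\Big(\frac m{200L}\Big)^{1/4},\qquad\sigma=s^2.$$
Since $m/L$ exceeds a large constant, we may assume that $s\ge16C_1$, $\log s\ge2C_1$, and $\log s\ge\frac15\log(m/L)$. In particular,
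$$L/s\le L/\log s\le5R.$$

In this section $\mathbb Z^k$ has its standard norm. For a list $J=(x_1,\dots,x_k)$ in $X$, let $\Lambda_J\le\mathbb Z^k$ be its lattice of relations.

**Proposition 7.** *There are a list $J$ in $X$ of length $k\le16L$ and a subgroup $M_0\le\Lambda_J$ such that:*

1. *$M_0^*$ is $(2s)^{-1}$-sparse;*
2. *$A_0=\mathbb Z^k/M_0$ has rank $d\le20R$;*
3. *under the map $A_0\to G$ induced by $J$, every $x\in X$ has a preimage of norm at most $1$.*

*Proof.* For a list $J$ of length $k$, a subgroup $M\le\Lambda_J$ and $t>1$, define
$$f_t(M)=\log\det M+(k-\operatorname{rk}M)\log t,\qquad F(J)=\min_{M\le\Lambda_J}f_s(M).$$
Note that $\det M\ge1$. Suppose $M$ minimizes $f_t$. Comparison with subgroups of $M$ shows that $M^*$ is $t^{-1}$-sparse. Comparison with groups containing $M$ shows that $\Lambda_J/M$ is torsion-free and $t$-sparse.

*Step 1: if $k\le17L$, then $F(J)\le2L+k/8$.*

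Let $M$ minimize $f_s$, and put $r=k-\operatorname{rk}M$, so that $\operatorname{rk}(\Lambda_J/M)\le r$. Apply (5) with all weights equal to $\sigma^2$, which is allowed because $k\sigma^2\le m$. By (3),
$$\rho\le\sigma^{-k}\,\theta(\sigma^{-1}M)\,\theta\big(\sigma^{-1}(\Lambda_J/M)\big)\le\frac{\sigma^{-r}}{\det M}\,\theta(\sigma M^*)\Big(\frac\sigma s\Big)^r\theta\big(s^{-1}(\Lambda_J/M)\big).$$
The lattice $\sigma M^*$ is $s$-sparse, and $s^{-1}(\Lambda_J/M)$ is $1$-sparse. Lemma 3(a) therefore gives
$$F(J)\le L+C_1k/s+C_1r.$$
Since $C_1r\le\frac12r\log s\le\frac12F(J)$ and $C_1/s\le1/16$, the claim follows.

*Step 2: choosing $J$.*

Start with the empty list, for which $F=0$. As long as possible, append an element of $X$ that increases $F$ by more than $1/4$. After $k\ge1$ steps we have $F(J)>k/4$, so Step 1 prevents $k$ from reaching $\lceil16L\rceil$. The final list satisfies
$$k\le16L,\qquad F(J)\le4L,\qquad F(J,x)\le F(J)+\tfrac14\quad\text{for all }x\in X.$$
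Let $M_0\le\Lambda_J$ minimize $f_{2s}$. Then property 1 holds. Since $f_{2s}/\log(2s)\le f_s/\log s$ pointwise,
$$d\le\frac{f_{2s}(M_0)}{\log(2s)}\le\frac{F(J)}{\log s}\le20R.$$

*Step 3: lifting the elements of $X$.*

Fix $x\in X$. Let $M'\le\Lambda_{(J,x)}$ attain $F(J,x)$, and put $M=M'\cap\mathbb Z^k\le\Lambda_J$. If $M'=M$, then $F(J,x)\ge F(J)+\log s$, which is impossible. So $M'=M\oplus\mathbb Z(-z,q)$ for some $z\in\mathbb Z^k$ and some integer $q\ge1$. Thus
$$F(J)+\tfrac14\ge F(J,x)=f_s(M)+\tfrac12\log\big(q^2+\operatorname{dist}(z,M_{\mathbb R})^2\big).$$
As $f_s(M)\ge F(J)$ and $e^{1/2}<2$, we conclude that
$$q=1,\qquad\operatorname{dist}(z,M_{\mathbb R})\le1,\qquad f_s(M)\le F(J)+\tfrac14.$$
In particular, $z$ maps to $x$.

By (2), $f_{2s}(M\cap M_0)+f_{2s}(M+M_0)\le f_{2s}(M)+f_{2s}(M_0)$. Minimality of $M_0$ then gives $f_{2s}(M\cap M_0)\le f_{2s}(M)$. Therefore
$$\big(\operatorname{rk}M-\operatorname{rk}(M\cap M_0)\big)\log2\le f_s(M)-f_s(M\cap M_0)\le\tfrac14.$$
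The two ranks must be equal, so $M_{\mathbb R}\subset(M_0)_{\mathbb R}$. Hence $z+M_0$ has norm at most $1$. ∎

## 5. Choosing the ellipsoid: proof of Theorem 2

Let $N=\ker(A_0\to G)$, and let $b_1,\dots,b_k\in A_0$ be the images of the standard basis vectors. Let $Y$ be the finite set of elements of $A_0$ that have norm at most $1$ and map into $X$. It contains the $b_j$ and maps onto $X$.

We now vary the norm on $A_0$. Choose coordinates on $(A_0)_{\mathbb R}\cong\mathbb R^d$. For $w$ in
$$\mathcal W=\Big\{w\in[0,\infty)^Y:\sum_yw_y\le m/20\Big\},$$
put
$$\Sigma_w=\sigma^2\sum_jb_jb_j^{\mathsf T}+\sum_{y\in Y}w_y\,yy^{\mathsf T},\qquad|a|_w^2=a^{\mathsf T}\Sigma_w^{-1}a.$$
Write $\det_w$ for determinants in this norm.

We prove both parts of the theorem together. Take $\psi(r)=r^2/(d+1)$ in case (a), and $\psi=\psi_*$ in case (b). For $B\le N$, put $r_B=\operatorname{rk}(A_0/B)$ and
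$$h_B(w)=-\log\det\nolimits_w(A_0/B)-\psi(r_B),\qquad h(w)=\min_{B\le N}h_B(w).$$

**Lemma 8.** *For every $w\in\mathcal W$ we have $h(w)\le\log(1/\rho)+\mathcal E$, where $\mathcal E=O(R)$ in case (a) and $\mathcal E=3$ in case (b).*

*Proof.* We use the theorem of Batson, Spielman and Srivastava [BSS]: for any finite family $a_i\in\mathbb R^l$ there are $t_i\ge0$, at most $4l$ of them nonzero, with
$$\sum a_ia_i^{\mathsf T}\preceq\sum t_ia_ia_i^{\mathsf T}\preceq9\sum a_ia_i^{\mathsf T}.$$
Apply it to the vectors $\sqrt{w_y}\,(y,1)\in\mathbb R^{d+1}$. We obtain weights $w'$ with support $Y'$ such that
$$|Y'|\le4(d+1),\qquad\sum w'_y\le9m/20,\qquad\sum w'_y\,yy^{\mathsf T}\succeq\sum w_y\,yy^{\mathsf T}.$$

Form $E=\mathbb Z^k\oplus\mathbb Z^{Y'}$ as in Lemma 6, with weight $\sigma^2$ on each of the first $k$ coordinates and weight $u_y=w'_y+\sigma^2$ on coordinate $y$. Since $d\le k\le16L$, we have $\operatorname{rk}E\le84L$. So the total weight is at most $9m/20+84L\sigma^2<m$.

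The natural surjection $E\to A_0$ induces the quotient norm $|a|^2=a^{\mathsf T}\Sigma^{-1}a$ on $A_0$, where
$$\Sigma=\sigma^2\sum_jb_jb_j^{\mathsf T}+\sum_{y\in Y'}u_y\,yy^{\mathsf T}\succeq\Sigma_w.$$
Let $\Lambda_1=\ker(E\to A_0)$. In the norms coming from $E$, (5) and (3) give
$$\rho\le\det E\cdot\theta(\Lambda_1)\,\theta(N)=\theta(\Lambda_1^*)\,\det A_0\cdot\theta(N).\tag{6}$$

We claim that $\Lambda_1^*$ is $(s/2)$-sparse. The intersection $\Lambda_1\cap\mathbb Z^k$ is $\sigma^{-1}M_0$, whose dual is $(s/2)$-sparse by Proposition 7. The lattice $\Lambda_1$ is obtained from it by adjoining, one at a time, the vectors $e_y-z_y$ for $y\in Y'$, where $z_y\in\mathbb Z^k$ lifts $y$. By the definition of $Y$, each successive quotient is infinite cyclic with a generator of norm at most
$$(u_y^{-1}+\sigma^{-2})^{1/2}\le2/s.$$
The extension property in Section 2 proves the claim.

In case (a), Lemma 3(a) gives $\log\theta(\Lambda_1^*)\le168C_1L/s=O(R)$. In case (b), the hypothesis on $m$ ensures $s/2\ge T(84L)$, so $\theta(\Lambda_1^*)\le3/2$.

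Now apply the corresponding part of Lemma 4 to $\theta(N)$ in (6). Using $\operatorname{rk}N\le20R$ and $\operatorname{rk}(N/B)\le r_B$, we get
$$\rho\le e^{\mathcal E}\max_{B\le N}e^{\psi(r_B)}\det(A_0/B).$$
Since $\Sigma\succeq\Sigma_w$, replacing $\det$ by $\det_w$ only increases the right side. ∎

Next we maximize $h$, in the spirit of John's ellipsoid theorem and the Kiefer–Wolfowitz theorem on optimal designs. The norms $|\cdot|_w$ are uniformly equivalent on the compact set $\mathcal W$. Hence only finitely many $B$ ever attain the minimum defining $h$, and $h$ is continuous.

Fix a maximizer $w$. Call $B$ *active* if $h_B(w)=h(w)$. Write $|y|_B$ for the norm of $y$ in $A_0/B$ induced by $|\cdot|_w$.

For each integer $j\ge0$ with $2^j\le d$, put
$$p_j=\frac{2^j}{2d}\ \text{ in case (a)},\qquad p_j=\frac1{(j+1)(j+2)}\ \text{ in case (b)},\qquad\ell_j^2=\frac{20\cdot2^{j+1}}{p_jm}.$$
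In both cases $\sum p_j\le1$.

**Lemma 9.** *There is an active $B$ such that either $r_B=0$, or, for the $j$ with $2^j\le r_B<2^{j+1}$, we have $|y|_B\le\ell_j$ for all $y\in Y$.*

*Proof.* First, the real spans of the active subgroups form a chain. Indeed, if active $B$ and $B'$ had incomparable spans, then (2) and the strict convexity of $\psi$ would give
$$h_{B\cap B'}(w)+h_{B+B'}(w)<h_B(w)+h_{B'}(w)=2h(w),$$
which is impossible.

Suppose the lemma is false. For each $j$ such that some active $B$ has $r_B\in[2^j,2^{j+1})$, take such a $B$ with $r_B$ least, and choose $y_j\in Y$ with $|y_j|_B>\ell_j$. By the chain property, this inequality holds for every active $B$ with $r_B$ in that interval. Let
$$w'=\frac m{20}\sum_jp_j\mathbf 1_{y_j}\in\mathcal W.$$

Fix an active $B$ with $2^j\le r_B<2^{j+1}$. Identify $A_0/B$ modulo torsion with $\mathbb Z^{r_B}$, and let $\Pi$ be the matrix of the quotient map. The quotient norm has matrix $(\Pi\Sigma_w\Pi^{\mathsf T})^{-1}$. So, as a function of $w$, $h_B$ equals $\frac12\log\det(\Pi\Sigma_w\Pi^{\mathsf T})$ plus a constant. Twice its derivative in the direction $w'-w$ is
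$$\operatorname{tr}\big((\Pi\Sigma_w\Pi^{\mathsf T})^{-1}\Pi\Sigma_{w'}\Pi^{\mathsf T}\big)-r_B\ \ge\ \frac m{20}\,p_j|y_j|_B^2-r_B\ >\ 2^{j+1}-r_B\ >\ 0.$$
Thus a small step towards $w'$ increases every active $h_B$, and hence increases $h$. This contradicts the choice of $w$. ∎

Take $B$ from Lemma 9. Let $A=A_0/B$ and $r=r_B$, and let $\phi:A\to G$ be the induced map. For nonzero $a\in\ker\phi$, the group $A/\langle a\rangle$ also competes in the minimum defining $h(w)$. If $a$ were torsion, it would give a smaller value. So $a$ has infinite order, and $\det_w(A/\langle a\rangle)=\det_w(A)/|a|_B$. Minimality now gives
$$|a|_B\ge e^{-(\psi(r)-\psi(r-1))}.\tag{7}$$

If $r=0$, then $\phi$ is injective. The subgroup $Q=\phi(A)$ contains $X$, and $|Q|=\operatorname{vol}Q=e^{h(w)}\le e^{\mathcal E}\rho^{-1}$, as required.

Otherwise let $\ell=\ell_j$, where $2^j\le r<2^{j+1}$, and give $A$ the norm $|\cdot|_B/\ell$. The image of $Y$ generates $A$ and lies in the unit ball. We obtain an ellipsoidal progression $Q\supset X$ of rank $r\le d\le20R$. By Lemma 8 and the bound $\omega_r\le(2\pi e/r)^{r/2}$,
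$$\operatorname{vol}Q=\omega_r\ell^re^{h(w)+\psi(r)}\le\rho^{-1}e^{\mathcal E+\psi(r)}\big(2\pi e\,\ell^2/r\big)^{r/2}.\tag{8}$$

*Case (a).* Here $\ell^2=80d/m$, $\psi(r)\le d$ and $(d/r)^r\le e^d$. So (8) gives $\operatorname{vol}Q\le e^{O(R)}\rho^{-1}m^{-r/2}$, and Lemma 5 gives the bound on $|Q|$. By (7), nonzero kernel elements have norm at least $e^{-2}/\ell$. This exceeds $2$ because $d\le16L$ and $m\ge CL$. Hence $Q$ is proper.

*Case (b).* Here $\ell^2=O(r\log^2(r+e)/m)$ and $e^{\psi(r)}=(80\log(r+e))^r$, so (8) gives the stated volume bound. The bound on the kernel follows from (7) and (4). It exceeds $2$ because $r\le16L$ and $m\ge CL\log^4(2L)$. Hence $Q$ is proper.

This proves Theorem 2. ∎

## 6. From ellipsoids to proper GAPs: proof of Theorem 1

The lattice points of a symmetric convex body in dimension $r$ can be covered by a GAP that is $r^{O(r)}$ times larger [vHK, S]. However, its image in $G$ need not be proper, and the standard repair costs $r^{O(r^2)}$ [TV3]. We avoid this loss by allowing two extra generators.

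**Lemma 10.** *Let $\Gamma$ be a lattice of rank $k\ge1$ with largest successive minimum $\lambda$. It has nonzero generators $c_0,\dots,c_k$, all of norm at most $33k\lambda$, such that:*

1. *$c_1,\dots,c_k$ generate a sublattice of odd index $q$, and $q\det\Gamma\le\prod_{i\ge1}|c_i|\le(33k)^{2k}\det\Gamma$;*
2. *the matrix with columns $c_i/|c_i|$, $1\le i\le k$, has all singular values in $[1/2,2]$.*

*Proof.* Take independent vectors attaining the successive minima $\lambda_1\le\dots\le\lambda_k$, and a basis $b_1,\dots,b_k$ of $\Gamma$ spanning the same flag. Write its Gram–Schmidt vectors as $\beta_ie_i$, with the $e_i$ orthonormal. Then $0<\beta_i\le\lambda_i$. After subtracting integer multiples of earlier basis vectors, we have $|b_i|\le\sqrt k\,\lambda_i$. Minkowski's second theorem gives
$$\prod\lambda_i\le k^{k/2}\det\Gamma,\qquad\prod|b_i|\le k^k\det\Gamma.\tag{9}$$

Let $M_i$ be the least power of $3$ with $M_i\beta_i\ge10k\lambda_i$. Put $c_0=b_k$ and
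$$c_i=M_ib_i+\sum_{j<i}a_{ij}b_j\qquad(1\le i\le k).$$
Choose the integers $a_{ij}$ in decreasing order of $j$, so that $|\langle c_i,e_j\rangle|\le\beta_j$ for $j<i$, and $3\nmid a_{i,i-1}$. This is possible because consecutive non-multiples of $3$ differ by at most $2$. Then
$$|c_i-M_i\beta_ie_i|\le\sqrt k\,\lambda_i\le\frac{M_i\beta_i}{10\sqrt k}.$$
So the matrix with columns $c_i/(M_i\beta_i)$ is within $1/10$ of the identity in operator norm. This gives property 2 and $|c_i|\le33k\lambda_i$. Property 1, with $q=\prod M_i$, follows from Hadamard's inequality and (9).

Finally, $\Gamma/\langle c_0,\dots,c_k\rangle$ is a finite $3$-group. It is trivial because $c_2,\dots,c_k,c_0$ form a triangular basis of $\Gamma$ modulo $3$. ∎

**Lemma 11.** *There is an absolute constant $C_2$ with the following property. Let $\Gamma$ be a lattice of rank $r\ge1$ generated by vectors of norm at most $1$. Let $\phi:\Gamma\to G$ be a homomorphism to a torsion-free group, and let $D\le\infty$ be the least norm of a nonzero element of $\ker\phi$.*

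*If $D>(2r)^{C_2}$, then $\phi(\{y:|y|\le1\})$ lies in a proper symmetric GAP of rank between $r$ and $r+2$ and of size at most $(2r)^{C_2r}/\det\Gamma$. If $D>(2r)^{C_2r}$, the rank can be taken to be $r$.*

*Proof.* Since $\Gamma$ is generated by vectors of norm at most $1$, every nonzero vector of $\Gamma^*$ has norm at least $1$.

We prove the last assertion first. By (9), $\Gamma^*$ has a basis $c_1,\dots,c_r$ with $\prod|c_i|\le r^r/\det\Gamma$. The GAP
$$\{y\in\Gamma:|\langle c_i,y\rangle|\le|c_i|\text{ for all }i\}$$
contains the unit ball of $\Gamma$ and has size at most $(3r)^r/\det\Gamma$. By Hadamard's inequality, the dual basis satisfies $|c_i||c_i^*|\le r^r$. So the GAP has diameter at most $2r^{r+1}<D$, and $\phi$ is injective on it.

For the first assertion, put $\tau=(33r)^{-2r}$.

*Splitting the lattice.* Repeatedly take the quotient by a shortest nonzero vector, as long as that vector has norm at most $\tau$. This produces a primitive sublattice $\Gamma_1\le\Gamma$ having a basis with Gram–Schmidt lengths at most $\tau$, and hence a basis of vectors of norm at most $r\tau$.

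The quotient $\Gamma_2=\Gamma/\Gamma_1$ has no nonzero vector of norm at most $\tau$. Banaszczyk's transference theorem [B] states that $\lambda_1(\Delta)\lambda_k(\Delta^*)\le k$ for every lattice $\Delta$ of rank $k$. So all successive minima of $\Gamma_2^*$ are at most $r/\tau$.

Let $p:\Gamma\to\Gamma_1$ be a group retraction, and let $p_0$ be the orthogonal projection onto $(\Gamma_1)_{\mathbb R}$. Then $p-p_0$ vanishes on $\Gamma_1$. It is therefore a real combination of at most $r^2$ maps $y\mapsto\langle u,y\rangle b$ with $u\in\Gamma_2^*$, $b\in\Gamma_1$ and $|u||b|\le r^2$. Subtracting the integer parts of the coefficients from $p$, we may assume that $\|p-p_0\|\le r^4$.

Since $(p-p_0)^2=0$, the isomorphism
$$\Gamma\to\Gamma_1\oplus\Gamma_2,\qquad y\mapsto(p(y),\,y+\Gamma_1)\tag{10}$$
and its inverse both have norm at most $\kappa=2r^4$. We cover the ball of radius $\kappa$ in each summand, omitting a summand if it is zero.

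*The first summand.* Apply Lemma 10 to $\Gamma_1$. We have $q\le1/\tau$ and $|c_i|\le33r^2\tau$, so $q|c_0|\le33r^2$. Put $H=2(\kappa+33r^2)$ and
$$P_1=\Big\{\sum_{i\ge0}t_ic_i:\ |t_0|\le\frac{q-1}2,\ \ |t_i|\le\frac H{|c_i|}\ \ (i\ge1)\Big\}.$$
The elements $t_0c_0$ represent each coset of $\langle c_i:i\ge1\rangle$ exactly once, so $P_1$ is proper. By property 2, it contains every element of $\Gamma_1$ of norm at most $\kappa$. Its elements have norm $O(r^5)$. By property 1, $|P_1|\le(3H)^r/\det\Gamma_1$.

*The second summand.* Apply Lemma 10 to $\Gamma_2^*$, of rank $k$, obtaining $c'_0,\dots,c'_k$. These vectors generate $\Gamma_2^*$, so the map $\iota(y)=(\langle c'_i,y\rangle)_{i=0}^k$ embeds $\Gamma_2$ as a direct summand:
$$\mathbb Z^{k+1}=\iota(\Gamma_2)\oplus\mathbb Zz.$$
Let $P_2=\{t\in\mathbb Z^{k+1}:|t_i|\le\kappa|c'_i|\text{ for all }i\}$. It contains $\iota(y)$ whenever $|y|\le\kappa$. Since $|c'_0|\le33r^2/\tau$, property 1 gives $|P_2|\le(2r)^{O(r)}/\det\Gamma_2$. By property 2, $\iota(y)\in P_2-P_2$ implies $|y|\le4\kappa\sqrt r$.

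*Combining the two.* Using (10) and $\iota$, regard $P=P_1\times P_2$ as a proper symmetric GAP in $\Gamma\oplus\mathbb Zz$. It has rank $r+1$ or $r+2$, has size at most $(2r)^{O(r)}/\det\Gamma$, and contains the unit ball of $\Gamma$. Elements of $(P-P)\cap\Gamma$ have norm $O(r^9)<D$, so $\phi$ kills none of them except $0$.

Since $D>1$, the group $G$ has a nonzero element $g$. Extend $\phi$ by setting $\phi(z)=Mg$ for an integer $M$. Each element of $(P-P)\setminus\Gamma$ is killed for at most one value of $M$, because $G$ is torsion-free. For a suitable $M$, therefore, $\phi$ is injective on $P$, and $\phi(P)$ is the required GAP. ∎

**Proof of Theorem 1.** Let $Q$, with data $(A,\phi)$ and rank $k\le20R$, come from either part of Theorem 2. Since $Q$ is proper and $G$ is torsion-free, $A$ is a lattice. If $k=0$, take $P=\{0\}$. So assume $k\ge1$. Then $R\ge1/20$ and
$$1/\det A=\operatorname{vol}Q/\omega_k\le k^{k/2}\operatorname{vol}Q.$$

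(a) Use Theorem 2(b). Since $m\ge(2L)^C$ with $C$ large, we have $k\le40L/\log m\le L$, and
$$\frac1{\det A}\le(2k)^{O(k)}\rho^{-1}m^{-k/2},\qquad D\ge\frac{\sqrt m}{(2k)^{O(1)}}>(2k)^{C_2}.$$
If $D>(2k)^{C_2k}$, Lemma 11 gives the required GAP, of rank $k$. Otherwise $m\le(2k)^{O(k)}$. Lemma 11 then gives a GAP of rank $r\in[k,k+2]$, and
$$m^{-k/2}\le m\cdot m^{-r/2}\le(2k)^{O(k)}m^{-r/2}.$$
This proves (a), with $r\le3k\le60R$.

(b) Where (a) applies, it implies (b). So assume $m\le(2L)^{O(1)}$. Then $R\gtrsim L/\log(2L)$, whence $m\le(R+2)^{O(1)}$. It therefore suffices to find a proper GAP of rank at most $k+2$ and size at most $(R+2)^{O(R)}\rho^{-1}$.

Use Theorem 2(a), which gives $1/\det A\le(R+2)^{O(R)}\rho^{-1}$. While the kernel has a nonzero vector of norm at most $(2k)^{C_2}$, take the quotient by a shortest one. That vector is primitive because $G$ is torsion-free. Each step multiplies $1/\det A$ by at most $(2k)^{C_2}$ and does not increase norms. After at most $k$ steps, either the lattice is zero and we take $P=\{0\}$, or Lemma 11 applies. ∎

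## 7. Sharpness

**The volume.** By Lemma 5, every ellipsoidal progression of rank $r\le n$ containing all the terms has volume at least $c^{r+1}\rho^{-1}n^{-r/2}$. For $m=\varepsilon n$, Theorem 2(a) attains this value up to a factor $C_\varepsilon^{R+1}$, after discarding the exceptional terms.

**The rank and the factor $r^{r/2}$.** Repeat each standard basis vector of $\mathbb Z^{2k}$ exactly $t$ times, where $t$ is at least a large constant, and put $m=kt$. Then $L\asymp k\log t$ and $R\asymp k$. A progression missing at most $m$ terms contains at least $k$ basis vectors, so it has rank at least $k$. Thus the rank bound $O(R)$ is optimal.

Now fix $t$ and let $k\to\infty$. Then $\rho^{-1}=e^{O(k)}$, and $r\asymp m\asymp k$ in Theorem 2(a). Since $|Q|\ge1$, the factor $r^{r/2}$ in the cardinality bound cannot be replaced by $r^{\alpha r}$ for any $\alpha<1/2$. In particular, (1) with an absolute constant is false in the exponential range.

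**The constant for GAPs.** Suppose Theorem 1(a) holds with some function $f(r)$ in place of $(2r)^{Cr}$. We show that $f(k)\ge(ck)^{k/2}$ for every $k\ge1$.

By the Minkowski–Hlawka theorem, there is a lattice $G\subset\mathbb R^k$ of determinant $1$ whose nonzero dual vectors have norm at least $c\sqrt k$. Let $v_1,\dots,v_n$ be its points of norm at most $t$. Put $m=n/3$ and let $t\to\infty$. Then $n\sim\omega_kt^k$, and Lemma 5 gives
$$\rho^{-1}\le C^kn^{1+k/2}.$$

Let $P$ be the GAP provided by the assumed theorem. Its rank $r$ stays bounded as $t\to\infty$. A proper subgroup of $G$ is disjoint from its translate by some member of a fixed basis, so it contains at most $(1/2+o(1))n$ of the points. Hence the generators of $P$ generate $G$, and $r\ge k$. If $r>k$, then $|P|\ge2n/3$ forces $|P|\rho\,m^{r/2}\to\infty$, which is impossible.

So for large $t$ we have $r=k$, and the generators form a basis of $G$. Each coordinate functional is then a nonzero dual vector, of norm at least $c\sqrt k$. A central slab containing two thirds of the points has width at least $ct/\sqrt k$. Hence every side of $P$ has length at least $c't$, and
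$$|P|\ge(c't)^k\ge(c''k)^{k/2}n.$$
It follows that $f(k)\ge|P|\rho\,m^{k/2}\ge(c'''k)^{k/2}$.

## Appendix: proof of Lemma 3(a)

We follow the argument of [RS], which draws on ideas of Shapira–Weiss, Bobkov, and Chung–Dadush–Liu–Peikert. We use Pisier's regular ellipsoids in place of the $\ell\ell^*$ estimate. Let $\gamma$ be the measure on $\mathbb R^k$ with density $e^{-\pi|x|^2}$. We need three facts about a symmetric convex body $K\subset\mathbb R^k$.

- **Pisier** [P, Chapter 7]. There is a centred ellipsoid $\mathcal D$ such that, for all $t\ge1$, $K$ is covered by at most $e^{Ck/t}$ translates of $t\mathcal D$, and $\mathcal D$ by at most $e^{Ck/t}$ translates of $tK$.
- **Cordero-Erausquin, Fradelizi and Maurey** [CFM]. For every symmetric matrix $H$, the function $u\mapsto\gamma(e^{uH}K)$ is log-concave.
- **Anderson's inequality.** $\gamma(K+x)\le\gamma(K)$ for all $x$.

*Step 1. If $\operatorname{vol}K=1$, then some $U\in SL_k(\mathbb R)$ satisfies $\gamma(tUK)\ge e^{-C_1k/t}$ for all $t\ge1$.*

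Apply a map of determinant $1$ that makes $\mathcal D$ a ball. Since $\operatorname{vol}\mathcal D\ge e^{-Ck}$, its radius is at least $c\sqrt k$. Let $\mathcal B$ be the ball of radius $\sqrt k$; it has $\gamma(\mathcal B)\ge1/2$. There is thus an absolute $t_0\ge1$ such that, for $t\ge t_0$, at most $e^{t_0k/t}$ translates of $tK$ cover $\mathcal B$. We consider three ranges of $t$.

- For $t_0\le t\le2t_0k$, Anderson's inequality gives $\gamma(tK)\ge\frac12e^{-t_0k/t}\ge e^{-3t_0k/t}$.
- At $t=2t_0k$ one translate suffices, so $\mathcal B\subset2t_0kK$ by symmetry and convexity. For larger $t$, Markov's inequality gives $\gamma(tK)\ge1-(2t_0k/t)^2/(2\pi)\ge e^{-3t_0k/t}$.
- For $1\le t\le t_0$, use $\gamma(tK)\ge t_0^{-k}\gamma(t_0K)$.

*Step 2. The Voronoi cell $V(S)$ of a stable lattice $S$ of rank $k$ satisfies $\gamma(tV(S))\ge e^{-C_1k/t}$ for $t\ge1$.*

We induct on $k$. Stable lattices form a compact set by Mahler's criterion, so we may take $S$ to minimize the left side.

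Suppose first that $S$ has a sublattice $S'$ of determinant $1$ with $0<\operatorname{rk}S'<k$. Then $S'$ and $S/S'$ are stable, and the orthogonal product $V(S')\times V(S/S')$ is a fundamental domain for $S$. The Voronoi cell has the largest Gaussian measure among fundamental domains, at every scale. The claim follows by induction.

Otherwise, all nearby lattices of determinant $1$ are stable. Put $K=tV(S)$, and let $H$ be symmetric with trace zero. The function
$$u\mapsto\gamma\big(tV(e^{uH}S)\big)=\int_K\max_{y\in S}e^{-\pi|e^{uH}(x-ty)|^2}\,dx$$
has a local minimum at $0$. The integrand is uniformly Lipschitz in $u$. For $x$ in the interior of $K$ and small $u$, the maximum is attained at $y=0$. By dominated convergence, the derivative at $0$ exists and equals that of $\gamma(e^{uH}K)$. This derivative therefore vanishes.

Log-concavity now gives $\gamma(e^HK)\le\gamma(K)$ for every such $H$. By polar decomposition, $\gamma(UK)\le\gamma(K)$ for all $U\in SL_k(\mathbb R)$. Step 1, applied to $V(S)$, completes the induction.

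*Step 3.* Let $S$ be stable and $K=tV(S)$. Since $K$ is symmetric,
$$1=\sum_{y\in S}\gamma(K+ty)\ge\sum_{y\in S}e^{-\pi t^2|y|^2}\gamma(K).$$
Hence $\theta(tS)\le e^{C_1k/t}$. In the canonical filtration of a $t$-sparse lattice, every $\alpha_l$ is at least $t$. Multiplying these bounds by means of (3) proves the lemma. ∎

## References

[B] W. Banaszczyk, *New bounds in some transference theorems in the geometry of numbers*, Math. Ann. 296 (1993).

[BSS] J. Batson, D. Spielman, N. Srivastava, *Twice-Ramanujan sparsifiers*, SIAM J. Comput. 41 (2012).

[CFM] D. Cordero-Erausquin, M. Fradelizi, B. Maurey, *The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems*, J. Funct. Anal. 214 (2004).

[FJLS] A. Ferber, V. Jain, K. Luh, W. Samotij, *On the counting problem in inverse Littlewood–Offord theory*, arXiv:1904.10425.

[GZ] F. Götze, A. Yu. Zaitsev, *New applications of Arak's inequalities to the Littlewood–Offord problem*, arXiv:1611.00831.

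[vHK] P. van Hintum, P. Keevash, *Sharp bounds for the Tao–Vu discrete John's theorem*, arXiv:2309.12386.

[LRR] B. Letwin, V. Reis, T. Rothvoss, *Strongly log-concave measures and lattices*, arXiv:2610.29238.

[NV] H. Nguyen, V. Vu, *Optimal inverse Littlewood–Offord theorems*, Adv. Math. 226 (2011); arXiv:1004.3967.

[P] G. Pisier, *The Volume of Convex Bodies and Banach Space Geometry*, Cambridge University Press, 1989.

[RS] O. Regev, N. Stephens-Davidowitz, *A reverse Minkowski theorem*, Ann. of Math. 199 (2024); arXiv:1611.05979.

[RV] M. Rudelson, R. Vershynin, *The Littlewood–Offord problem and invertibility of random matrices*, Adv. Math. 218 (2008).

[S] D. Solunov, *Improved bounds for a discrete John-type theorem*, arXiv:2607.08937.

[T] T. Tao, *Inverse theorems for sets and measures of polynomial growth*, arXiv:1507.01276.

[TV1] T. Tao, V. Vu, *Inverse Littlewood–Offord theorems and the condition number of random discrete matrices*, Ann. of Math. 169 (2009).

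[TV2] T. Tao, V. Vu, *A sharp inverse Littlewood–Offord theorem*, Random Structures Algorithms 37 (2010).

[TV3] T. Tao, V. Vu, *John-type theorems for generalized arithmetic progressions and iterated sumsets*, Adv. Math. 219 (2008).
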